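\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\tr}{\mathrm T}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Cluster variables for all leaves]{Cluster variables for all symplectic leaves of rational loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

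\begin{abstract}
Let $G$ be a connected reductive group. We prove that every symplectic leaf of the group of rational loops in $G$, with the trigonometric Sklyanin bracket, is a cluster variety up to codimension two. The zeros and poles of the loops may be of arbitrary type. For $GL_n$ we quantize all these leaves by solutions of the $RTT$ relation over quantum tori. We also obtain cluster structures on the leaves of the affine reflection equation that are regular at the fixed points of the involution. These include all leaves of the Poisson space of unipotent upper-triangular matrices $\mathbb A$ on which neither $1$ nor $-1$ is a multiple eigenvalue of $\mathbb A\mathbb A^{-\tr}$. This last condition cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction and known facts}

Chekhov showed in \cite{Ch} how a planar directed network on a disc produces a solution of the $RTT$ relation with a spectral parameter. Split the quantum transport matrix \cite{ChSh} of the network into blocks $M_{\alpha\beta}$, with $M_{12}$ square. Then $T(t)=M_{21}+tM_{22}(1-tM_{12})^{-1}M_{11}$ satisfies
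\begin{equation}\label{RTT}
(tR-sR^{-\tr})\,T_1(t)T_2(s)=T_2(s)T_1(t)\,(tR-sR^{-\tr}),
\end{equation}
where the subscripts of $T$ indicate tensor factors and
\[
R=q\sum_iE_{ii}\otimes E_{ii}+\sum_{i\ne j}E_{ii}\otimes E_{jj}+(q-q^{-1})\sum_{i>j}E_{ij}\otimes E_{ji}.
\]
The semiclassical statement, for the trigonometric Sklyanin bracket, is due to Gekhtman, Shapiro and Vainshtein \cite{GSV}.

Networks thus give examples of finite-dimensional symplectic leaves with cluster coordinates. The converse problem is to decide whether \emph{every} leaf has such coordinates. Two cases of it are raised in \cite{Ch}: the periodic reductions $M_{12}^N=1$, and the leaves of the reflection equation.

The answer is known when the loop and its inverse are Laurent polynomials. The leaves then lie in affine double Bruhat cells, whose cluster structures were studied in \cite{W1,W2,FM,SW} and are closely related to dimer models \cite{GK}. A general rational loop also has zeros and poles in $\C^*$. That their Smith normal forms label the leaves is familiar for Sklyanin brackets \cite{HM,Sh,EP}. The difficulty is caused by non-generic Smith forms, for example a residue of rank two. On a network such a condition is a system of equations on the weights. Bershtein, Gavrylenko, Marshakov and Semenyakin treat similar conditions on dimer models as Hamiltonian reductions, and conjecture that the reduced spaces have cluster structures \cite{BGMS}. Related cluster constructions are known for trigonometric zastava \cite{FKRD} and for $K$-theoretic Coulomb branches of quivers \cite{SS}. For the reflection equation, there are cluster coordinates on generic leaves \cite{ChSh,Choi} and cluster structures on $SL_n/SO_n$ \cite{Ye}.

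The goal of this paper is to solve the converse problem for invertible loops. We prove three results.
\begin{enumerate}
\item For every connected reductive $G$, every symplectic leaf of $G(\C(t))$ is a cluster variety up to codimension two (Theorem~\ref{th:main}).
\item For $GL_n$, every leaf comes from a solution of \eqref{RTT} over a quantum torus (Theorem~\ref{th:quantum}).
\item Every leaf of the affine reflection equation that is regular at $t=\pm1$ is a cluster variety (Theorem~\ref{th:twisted}). Without the regularity condition this fails already for $3\times3$ matrices (Example~\ref{ex:cayley}).
\end{enumerate}

The proof of the first result has two steps. We first move all zeros and poles to $t=0$ along a fixed flag. This embeds an affine double Bruhat cell as an open Poisson subvariety in each family of leaves. The construction was suggested by the open embeddings of zastava into affine Grassmannian slices \cite{BFN}, and by Mellit's replacement of conjugacy classes by braids \cite{Me}. We then show that one log-canonical torus already determines a cluster structure: the symplectic form forces every divisor outside the torus to be a mutation. This is a converse to the description of cluster varieties as blowups by Gross, Hacking and Keel \cite{GHK}, and it follows the point of view of \cite{HK}.

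\section{Rational loops and their symplectic leaves}

\subsection{The Sklyanin bracket}

{\bf Conventions.} Let $G$ be a connected reductive complex group with opposite Borel subgroups $B,B^-$ and maximal torus $H=B\cap B^-$. Fix a nondegenerate invariant symmetric form on $\g$ that is rational on cocharacters. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$, and let $\Omega_\h\in\h\otimes\h$ be dual to the form. For $GL_n$ we take the trace form and the upper-triangular $B$.

Put $K=\C(t)$, and let $K_z\supset O_z$ be its completion at $z\in\mathbb P^1$ and the ring of integers. Put $I_z=G(O_z)$ for $z\in\C^*$, and
\[
I_0=\{g\in G(O_0):g(0)\in B\},\qquad I_\infty=\{g\in G(O_\infty):g(\infty)\in B^-\}.
\]
The extended affine Weyl group $\widetilde W$ consists of the elements $t^\lambda w$ with $\lambda$ a cocharacter of $H$ and $w$ in the Weyl group. Its length function is $\ell$, and $\deg(t^\lambda w)$ is the class $[\lambda]\in\pi_1(G)$. We use the same letters for elements of $\widetilde W$ and for their representatives in $G(\C[t^{\pm1}])$. Elements of length zero normalize $I_0$ and $I_\infty$.

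The trigonometric $r$-matrix is
\[
r(t,s)=\frac{t+s}{2(t-s)}\,\Omega_\h+\sum_{\alpha>0}\Bigl(\frac{s}{t-s}\,e_\alpha\otimes e_{-\alpha}+\frac{t}{t-s}\,e_{-\alpha}\otimes e_\alpha\Bigr),
\]
and the Sklyanin bracket is $\{T_1(t),T_2(s)\}=[r(t,s),T_1(t)T_2(s)]$. For $GL_n$ it is the semiclassical limit of \eqref{RTT}. In the right trivialization its Poisson tensor is
\[
\Pi(T)=r(t,s)-(\Ad_{T(t)}\otimes\Ad_{T(s)})\,r(t,s).
\]
We have $\Pi(TT')=\Pi(T)+\Ad_T\Pi(T')$, so multiplication is a Poisson map. For $T\in G(K)$ the pole at $t=s$ cancels, and $\Pi(T)$ lies in $\g(K)\otimes_\C\g(K)$. Let $\mathcal D_T\subset\g(K)$ be the smallest subspace with $\Pi(T)\in\mathcal D_T\otimes\mathcal D_T$. It is the span of the Hamiltonian vector fields at $T$.

\begin{remark}
Rational loops are the natural class here. For a formal loop $T\in G(\C((t)))$, the tensor $\Pi(T)$ agrees with $(\Ad_{T(t)}-\Ad_{T(s)})/(t-s)$ up to a term of finite rank and invertible factors. By Kronecker's theorem on Hankel matrices, it has finite rank exactly when $\Ad_T$ is rational. For $GL_n$, all finite-dimensional leaves therefore lie in $G(K)$ after multiplication by a scalar series, which is a Poisson automorphism.
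\end{remark}

Let $\mathfrak d$ be the restricted product of the $\g(K_z)$, with the pairing $\sum_z\Res_z(\xi,\xi')\,dt/t$. Put $\mathfrak i=\prod_z\operatorname{Lie}I_z$. Let $\mathfrak k\subset\mathfrak i$ be defined by the condition that the $\h$-components of $\xi_0(0)$ and $\xi_\infty(\infty)$ add up to zero. Partial fractions, applied to $\h$ and to each root space, give
\begin{equation}\label{manin}
\mathfrak d=\g(K)\oplus\mathfrak k,\qquad \mathfrak i=\h\oplus\mathfrak k.
\end{equation}
Pairing $\xi\in\mathfrak d$ with the second factor of $r(t,s)$ gives the projection $\operatorname{pr}\xi$ to $\g(K)$ along $\mathfrak k$. Indeed, the result is zero for $\xi\in\mathfrak k$, and it is $\xi$ for $\xi\in\g(K)$ by the residue theorem. Hence $\Pi(T)$ sends $\xi$ to $\operatorname{pr}\xi-\Ad_T\operatorname{pr}\Ad_T^{-1}\xi$. This vanishes for $\xi\in\g(K)$. Letting $\xi$ run over $\mathfrak k$, we obtain
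\begin{equation}\label{DT}
\mathcal D_T=\g(K)\cap(\mathfrak k+\Ad_T\mathfrak k).
\end{equation}

\subsection{Strata}

\begin{definition}
Let $u,v\in\widetilde W$. Let $\mu=(\mu_z)_{z\in\C^*}$ be a family of Weyl orbits of cocharacters, almost all zero. The \emph{stratum} $S(u,v,\mu)$ consists of the loops $T\in G(K)$ with
\[
T\in I_0uI_0,\qquad T\in I_\infty vI_\infty,\qquad T\in I_z(t-z)^{\mu_z}I_z\quad(z\in\C^*).
\]
\end{definition}

The strata partition $G(K)$. For $GL_n$, the family $\mu$ is the Smith normal form. The strata with $\mu=0$ are the affine double Bruhat cells. Write $\Gr_z^{\mu_z}=I_z(t-z)^{\mu_z}I_z/I_z$.

\begin{lemma}\label{lm:strata}
A nonempty stratum $S=S(u,v,\mu)$ is a smooth irreducible quasi-affine Poisson variety of dimension $\dim H+\ell(u)+\ell(v)+\sum_z\dim\Gr_z^{\mu_z}$. The torus $H\times H$ acts on it by Poisson automorphisms. The vector fields of this action and the Hamiltonian vector fields span every tangent space.
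\end{lemma}

\begin{proof}
A family $y$ of cosets $y_z\in G(K_z)/I_z$, almost all trivial, is a $G$-bundle on $\mathbb P^1$ with Borel reductions at $0$ and $\infty$ and with a rational trivialization. Let $o$ be the trivial family, and call $y$ \emph{standard} if $y=To$ for some $T\in G(K)$. The standard bundle has automorphism group $H$. It has no infinitesimal deformations, because $\mathfrak d=\g(K)+\mathfrak i$. So being standard is an open condition in families, and $T\mapsto To$ makes $S$ an $H$-torsor over the standard locus of
\begin{equation}\label{Y}
Y=I_0uI_0/I_0\times I_\infty vI_\infty/I_\infty\times\prod_z\Gr_z^{\mu_z}.
\end{equation}
This gives smoothness, irreducibility and the dimension. In a faithful representation, $S$ is locally closed in an affine variety of loops $T$ such that $T^{\pm1}$ have bounded poles at finitely many fixed points. So $S$ is quasi-affine.

The tangent space at $T$ is contained in $\g(K)\cap(\mathfrak i+\Ad_T\mathfrak i)$. The latter space maps to the tangent space of $Y$ with kernel $\Ad_T\h$, so the two have the same dimension. By \eqref{manin} and \eqref{DT}, the tangent space is $\mathcal D_T+\h+\Ad_T\h$. In particular $\Pi$ is tangent to $S$. Finally, $\Pi$ vanishes on $H$.
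\end{proof}

The symplectic leaves of $G(K)$ are the leaves of these Poisson varieties. Since a standard bundle has degree zero, a nonempty stratum satisfies
\begin{equation}\label{degree}
\deg u-\deg v+\sum_z[\mu_z]=0.
\end{equation}
The converse will follow from Theorem~\ref{th:move}.

\section{An open torus in every stratum}

\subsection{Affine double Bruhat cells}

We recall the factorization coordinates \cite{W1,FM}. Let $s_j$ be the simple affine reflections, and $x_j(a)=\exp(ae_j)$, $y_j(a)=\exp(af_j)$ the corresponding root subgroups. For $a\neq0$,
\[
x_j(a)\in I_0\cap I_\infty s_jI_\infty,\qquad y_j(a)\in I_\infty\cap I_0s_jI_0 .
\]
Suppose that $\deg u=\deg v$. Choose reduced words $u=s_{i_1}\cdots s_{i_b}\tau$ and $v=s_{j_1}\cdots s_{j_c}\tau$ with $\ell(\tau)=0$, and put
\begin{equation}\label{word}
T=y_{i_1}(a_1)\cdots y_{i_b}(a_b)\,x_{j_1}(a_{b+1})\cdots x_{j_c}(a_{b+c})\,\eta\,\tau,\qquad a_k\in\C^*,\ \eta\in H.
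\end{equation}
Let $\beta_k$ be the finite part of the simple affine root of the $k$th letter. Put $\gamma_k=\beta_k$ for a letter $x$, and $\gamma_k=-\beta_k$ for a letter $y$.

\begin{lemma}\label{lm:word}
Formula \eqref{word} is an open embedding of a torus into $S(u,v,0)$, on which $H\times H$ acts by translations. Functions of $\eta$ Poisson commute, and for $k<l$ and a character $\chi$,
\[
\{a_k,a_l\}=\tfrac12(\beta_k,\gamma_l)\,a_ka_l,\qquad \{a_k,\chi(\eta)\}=\tfrac12(\beta_k,\chi)\,a_k\chi(\eta).
\]
\end{lemma}

\begin{proof}
Since the words are reduced, $T$ lies in $S(u,v,0)$ and the coset $TI_0$ determines $a_1,\dots,a_b$. After these factors are removed, the coset modulo $I_\infty$ determines the remaining $a_k$. An injective morphism between smooth irreducible complex varieties of equal dimension is an open embedding.

We have $\Pi(\eta\tau)=0$ by \eqref{DT}, because $\Ad_{\eta\tau}$ preserves $\mathfrak k$. If $e$ is the Chevalley generator of the $k$th letter, then $\Pi(\exp ae)=\frac a2\,e\wedge\beta_k$, where $\h^*$ is identified with $\h$. This is the standard cobracket of the affine Kac--Moody algebra. The brackets follow from multiplicativity, on moving the Cartan element $\beta_k$ to the right end of the word.
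\end{proof}

\subsection{Moving the zeros and poles to the origin}

Fix $(u,v,\mu)$ satisfying \eqref{degree}. Choose a Borel subgroup $B'\supset H$ such that every affine root $\beta>0$ with $u^{-1}\beta<0$ has a $B'$-positive finite part. To find one, take a regular vector pointing from the $u$-translate of the base alcove to the base alcove, and let $B'$ be given by the roots that are positive on it. Take every $\mu_z$ to be $B'$-dominant, and put
\[
\lambda=\sum_z\mu_z,\qquad h(t)=\prod_z(1-z/t)^{\mu_z}\in H(K).
\]
A positive affine root made negative by $t^\lambda$ has a $B'$-negative finite part. Therefore
\begin{equation}\label{add}
\ell(t^\lambda u)=\ell(t^\lambda)+\ell(u).
\end{equation}

Let $N$ be the unipotent radical of $B'$, and put $N_z=N(K_z)\cap I_z$. We have $h(\infty)=1$ and $h\in t^{-\lambda}H(O_0)$. Dominance gives
\begin{equation}\label{contract}
h^{-1}N_0h\subset N_0,\qquad hN_zh^{-1}\subset N_z\ \ (z\ne0),\qquad I_0t^\lambda I_0=N_0t^\lambda I_0.
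\end{equation}
Applying \eqref{manin} to the root spaces, by induction on the height, gives the following fact.
\begin{quote}
$(*)$ For any $n_z\in N(K_z)$, almost all lying in $N_z$, there is a unique $\phi\in N(K)$ with $\phi\,n_z\in N_z$ for all $z\in\mathbb P^1$.
\end{quote}

The orbit $N_z(t-z)^{\mu_z}I_z/I_z$ is the open cell of $\Gr_z^{\mu_z}$. Let $S^\circ=S^\circ(u,v,\mu)$ be the open subset of the stratum on which $TI_z$ lies in this cell for every $z\in\C^*$. For $T\in S^\circ$, write $T\in n_zhI_z$ with $n_z\in N_z$. By $(*)$, applied to the elements $h^{-1}n_zh$, there is a unique $\phi\in N(K)$ with
\[
\phi\in N_0,\qquad \phi\in N_\infty,\qquad \phi h^{-1}T\in I_z\quad(z\in\C^*).
\]

\begin{theorem}\label{th:move}
The map $\Phi(T)=\phi h^{-1}T$ is an $H\times H$-equivariant Poisson isomorphism
\[
S^\circ(u,v,\mu)\longrightarrow S(t^\lambda u,v,0).
\]
\end{theorem}

\begin{proof}
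\emph{Bijectivity.} At $\infty$ we have $\phi h^{-1}\in I_\infty$. At $0$ we have $\Phi(T)\in I_0t^\lambda I_0uI_0=I_0t^\lambda uI_0$, by \eqref{add}. So $\Phi$ takes values in the stated cell.

Conversely, let $T_0\in S(t^\lambda u,v,0)$. By \eqref{add} and \eqref{contract}, $T_0\in n_0t^\lambda I_0uI_0$ for an element $n_0\in N_0$, unique modulo $h^{-1}N_0h$ on the right. By $(*)$ there is a unique $\psi\in N(K)$ with $\psi\in N_z$ for $z\ne0$ and $\psi hn_0h^{-1}\in N_0$. Put $\Psi(T_0)=\psi hT_0$. This loop lies in $I_0uI_0$, in $I_\infty vI_\infty$, and in $N_zhI_z$ for $z\in\C^*$. So it lies in $S^\circ$.

By \eqref{contract}, the element $h^{-1}\psi^{-1}h$ lies in $N_0$ and in $N_\infty$. It is therefore the element $\phi$ attached to $\Psi(T_0)$, and $\Phi\Psi=\mathrm{id}$. In the other direction, for $T_0=\Phi(T)$ we may take $n_0=\phi$. The element $h\phi^{-1}h^{-1}$ lies in $N_\infty$, and in $n_zhN_zh^{-1}\subset N_z$ for $z\in\C^*$. It therefore equals $\psi$, and $\Psi\Phi=\mathrm{id}$.

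The solution of $(*)$ is obtained by finitely many linear steps, so $\Phi$ is a morphism. A bijective morphism of smooth varieties is an isomorphism. Equivariance follows from the uniqueness of $\phi$.

\emph{The Poisson property for $u=1$ and $\ell(v)=0$.} Here $B'$ may be arbitrary. Let $\mathcal F_\chi$ be the space of regular functions on $G$ with $f(n\eta g)=\chi(\eta)f(g)$ for $n\in N$, $\eta\in H$. Write $r=\sum r^{ab}\,\xi_a\otimes\xi_b$, and let the $\xi_a$ act as left-invariant vector fields. They preserve each $\mathcal F_\chi$. For $f\in\mathcal F_\chi$ and $f'\in\mathcal F_{\chi'}$,
\begin{multline*}
\{f(T(t)),f'(T(s))\}=\frac{t+s}{2(t-s)}(\chi,\chi')\,f(T(t))f'(T(s))\\
-\sum r^{ab}(t,s)\,(\xi_af)(T(t))\,(\xi_bf')(T(s)).
\end{multline*}
The other terms vanish, because one of $e_{\pm\alpha}$ lies in $\operatorname{Lie}N$. The map $\Phi$ multiplies $f(T(t))$ by $\chi(h(t))^{-1}$, which depends only on $\chi$ and $t$. Hence it preserves these brackets.

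It remains to see that these functions separate the points of $S(t^\lambda,v,0)$, since their differentials then span the generic cotangent space. If they agree at $T_0$ and $T_0'$, then $T_0'=nT_0$ with $n\in N(K)$. Clearly $n\in N_z$ for $z\in\C^*$, and $n\in N_\infty$ because $\ell(v)=0$. At $0$, both loops lie in $N_0t^\lambda I_0$, so $n\in N_0\,(t^\lambda N_0t^{-\lambda})\,N_0=N_0$. By $(*)$, $n=1$.

\emph{The general case.} Let $\tau$ have length zero and degree $[\lambda]$. The element $\phi$ depends only on the cosets $TI_z$ with $z\in\C^*$. Hence
\[
\Phi(T'T'')=\Phi(T')\,T''\qquad\text{for }T'\in S^\circ(1,\tau,\mu),\ T''\in S(u,\tau^{-1}v,0).
\]
By \eqref{add} and Lemma~\ref{lm:word}, the products on the right are dense in $S(t^\lambda u,v,0)$. Since multiplication is Poisson, the previous case shows that $\Phi$ is Poisson.
\end{proof}

\begin{remark}\label{rm:divisors}
The variety $\Gr_z^{\mu_z}$ is an affine bundle over a partial flag variety. The complement of its open cell has one prime divisor for each simple root $\alpha$ of $B'$ with $\langle\alpha,\mu_z\rangle>0$. By \eqref{Y}, the preimage of such a divisor in the stratum is irreducible or empty. So $S\setminus S^\circ$ is a union of prime divisors, at most one for each such pair $(z,\alpha)$.
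\end{remark}

\section{From one torus to a cluster structure}

\subsection{Charts and seeds}

In this section $S$ is a smooth irreducible quasi-affine Poisson variety. A torus $\HH$ acts on $S$ by Poisson automorphisms. We assume that its vector fields and the Hamiltonian vector fields span every tangent space.

\begin{definition}
A \emph{toric chart} of $S$ consists of a lattice $\Lambda$ with a rational skew form, and a homomorphism $m\mapsto X^m$ from $\Lambda$ to the nonzero $\HH$-semi-invariant rational functions on $S$, such that:
\begin{itemize}
\item $\{X^m,X^{m'}\}=\langle m,m'\rangle X^{m+m'}$;
\item the resulting map from $S$ to $\TT=\operatorname{Hom}(\Lambda,\C^*)$ is birational, and every prime divisor of $\TT$ is, as a valuation, a prime divisor of $S$.
\end{itemize}
Thus $\TT$ embeds in $S$ as an open subset outside codimension two. The other prime divisors of $S$ are called \emph{missing}. They are finite in number and $\HH$-stable.
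\end{definition}

We use cluster Poisson varieties \cite{FG} in the lattice form of \cite{GHK}. A \emph{seed} on $\TT$ is a finite family of triples $(e_k,c_k,\nu_k)$, called vertices. Here $e_k\in\Lambda$ is primitive, $c_k\in\C^*$, and $\nu_k\colon\Lambda\to\Z$ is nonzero and is a positive multiple of $\langle e_k,\cdot\rangle$. The cluster variables are $X_k=-X^{e_k}/c_k$. The exchange matrix $\varepsilon_{lk}=\nu_k(e_l)$ is skew-symmetrizable. As for dimer models, the $X_k$ may obey monomial relations, which amounts to fixing some Casimirs.

The \emph{mutation} at $k$ is the torus $\TT_k$ with characters
\begin{equation}\label{mut1}
X'^{\,m}=X^m(1+X_k)^{-\nu_k(m)}
\end{equation}
and with the following seed, where $l\ne k$:
\begin{equation}\label{mut2}
\begin{aligned}
X'_k&=X_k^{-1},& X_l'&=X_l\,(1+X_k^{-\operatorname{sgn}\varepsilon_{lk}})^{-\varepsilon_{lk}},\\
\nu'_k&=-\nu_k,& \nu_l'&=\nu_l-\min(0,\nu_l(e_k))\,\nu_k .
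\end{aligned}
\end{equation}
The map \eqref{mut1} preserves the log-canonical bracket.

\begin{definition}\label{df:cluster}
We call $S$ a \emph{cluster variety} if it has a toric chart $\TT$ with a seed such that every sequence of mutations leads to a toric chart, and such that $\TT$ and its neighbours $\TT_k$ cover $S$ outside codimension two.
\end{definition}

For a cluster variety, a rational function is regular exactly when it is a Laurent polynomial in every chart of the mutation class. In other words, $\C[S]$ is the upper cluster algebra.

\begin{theorem}\label{th:criterion}
If $S$ has a toric chart, then it is a cluster variety. The vertices of the seed correspond to the missing divisors $D_k$, and the seed is determined by
\[
\nu_k(m)=\ord_{D_k}X^m,\qquad X_k|_{D_k}=-1 .
\]
The symplectic leaves of $S$ are the fibres of the Casimir monomials, and $\HH$ permutes them transitively. The charts restrict to a cluster structure on each leaf.
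\end{theorem}

\begin{proof}
\emph{Step 1: the leaves.} The $\HH$-orbit of any leaf is open. Since $S$ is connected, there is only one such orbit, and the bracket has constant rank $2r$.

Let $\Lambda_0$ be the kernel of the skew form. For $m\in\Lambda_0$, a component of the divisor of $X^m$ would be tangent to all Hamiltonian vector fields and to the action of $\HH$. This is impossible, so $X^m$ is a unit. We obtain an equivariant morphism $C\colon S\to\operatorname{Hom}(\Lambda_0,\C^*)$. It is dominant and constant on leaves, so $\HH$ acts transitively on its target. Hence $C$ is smooth, with fibres of dimension $2r$, and the components of the fibres are the leaves. The open set on which $S$ agrees with $\TT$ is $\HH$-stable, so it meets every leaf. The fibres of $C$ on $\TT$ are irreducible, and hence so are the fibres on $S$.

Let $\omega$ be the symplectic form on the fibres. The product of $\omega^r$ with the invariant volume form of the base is a regular, nowhere vanishing form on $S$. Up to a constant it equals
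\[
\Theta=\bigwedge_i d\log X^{m_i},\qquad (m_i)\text{ a basis of }\Lambda .
\]

\emph{Step 2: a character is constant on each missing divisor.} Let $D$ be missing, and put $\nu(m)=\ord_DX^m$. Suppose that $\nu=0$. Then the map to $\TT$ is defined at the generic point of $D$. It is \'etale there, because $\Theta$ does not vanish, and so $D$ is not missing. Hence $\nu\neq0$. Since $\nu$ vanishes on $\Lambda_0$, it is a positive multiple of $\langle e,\cdot\rangle$ for some $e\in\Lambda$.

Complete $e$ to a Darboux basis of $(\Lambda/\Lambda_0)\otimes\mathbb Q$, with $e'$ conjugate to $e$. Then $\nu(e')\ne0$, and $\nu$ vanishes on the other basis vectors. So, along $D$,
\[
\omega=\pm\,d\log X^{e'}\wedge d\log X^e+\text{regular terms}.
\]
The divisor $D$ is $\HH$-stable, so it is generically transverse to the fibres of $C$. As $\omega$ is regular, its residue vanishes. Therefore $X^e|_D$ is locally constant on the fibres of $C|_D$.

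In particular, $X^e$ is invariant under the identity component of the subgroup of $\HH$ acting trivially on the base. After replacing $e$ by a positive multiple and adding an element of $\Lambda_0$, we may therefore assume that $X^e$ is $\HH$-invariant. Then $X^e$ is constant on $D$. Replace $e$ by the primitive vector on its ray, and write $x=X^e$ and $x|_D=c$.

\emph{Step 3: the missing divisor is a mutation.} Choose a basis $e,m_2,\dots,m_{d-1}$ of $\ker\nu$, and complete it to a basis of $\Lambda$ by $m_d$, with $p=\nu(m_d)>0$. Put $x_i=X^{m_i}$ and $w=X^{m_d}$. Then
\[
\Theta=\pm\frac{x-c}{x}\;d\log(x-c)\wedge d\log w\wedge\bigwedge_{1<i<d}d\log x_i .
\]
A wedge product of logarithmic differentials has at most a simple pole along $D$, while $\Theta$ does not vanish there. Hence $\ord_D(x-c)=1$, and the wedge product has a nonzero residue. With $w'=w(x-c)^{-p}$, this residue is $\pm\,d\log w'\wedge\bigwedge d\log x_i$. So $w'$ and the $x_i$ are algebraically independent on $D$.

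It follows that the local ring of $D$ dominates the local ring of the divisor $\{x=c\}$ in the torus with coordinates $x,x_i,w'$. Both are discrete valuation rings of the same field, so they coincide. Thus $D$ is the divisor $D(p)$ with the valuation
\begin{equation}\label{val}
\ord_{D(p)}\sum_jg_jw^j=\min_j\,(\ord_{x=c}g_j+pj),\qquad g_j\in\C(x,x_2,\dots,x_{d-1}).
\end{equation}
We use this notation for all $p\in\Z$, so that $D(0)$ is the divisor $\{x=c\}$ of $\TT$. The independence also shows that the only characters with a constant nonzero value on $D$ are the powers of $x$. So $D$ determines $(e,c,\nu)$.

We have now defined a seed. For $D=D_k$, the torus $\TT_k$ of \eqref{mut1} has the same prime divisors as $\TT$, except that $D(0)$ is replaced by $D_k$. Hence $\TT_k$ is a toric chart, and $\TT$ and its neighbours contain every prime divisor of $S$.

\emph{Step 4: iteration.} The missing divisors of $\TT_k$ are $D(0)$ and the $D_l$ with $l\ne k$. We show that the seed they define is \eqref{mut2}. For $D(0)$ this is immediate from \eqref{mut1}.

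We claim that $X_k$ is not identically $-1$ on $D_l$. Otherwise $e_l=\pm e_k$, and $D_l=D(p')$ with $p'\ne0,p$. Then $S$ contains three divisors $D(p_1),D(p_2),D(p_3)$ with $p_1<p_2<p_3$. Let $f=\sum g_jw^j$ be regular on $S$. By \eqref{val} for $p_1$ and $p_3$, every term with $j\ne0$ vanishes on $D(p_2)$. So $f|_{D(p_2)}$ does not depend on the coordinate $w(x-c)^{-p_2}$. This is impossible, since regular functions separate the points of a quasi-affine variety.

Therefore $\ord_{D_l}(1+X_k)=\min(0,\nu_l(e_k))$, which gives the formula for $\nu'_l$. The numbers $\nu_l(e_k)$ and $\varepsilon_{lk}$ have opposite signs, or both vanish. So the function $X_l'$ of \eqref{mut2} equals $-1$ on $D_l$. It is a constant times $X'^{\,e_l'}$, where $e_l'=e_l+\max(0,\varepsilon_{lk})e_k$. This vector is primitive, being either $e_l$ or the image of $e_l$ under a transvection. Also, $\nu_l'$ is a positive multiple of $\langle e_l',\cdot\rangle$. By the uniqueness in Step~3, the new seed is \eqref{mut2}.

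Steps 2--4 apply to any toric chart. By induction, all iterated mutations are toric charts. Finally, all the exceptional sets of codimension two are $\HH$-stable. So they meet each leaf in codimension at least two, and the structure restricts to the leaves.
\end{proof}

\subsection{The cluster structure on the leaves}

We can now prove the main theorem of the paper.

\begin{theorem}\label{th:main}
Let $G$ be a connected reductive group. The stratum $S(u,v,\mu)$ is nonempty exactly when \eqref{degree} holds. It is then a single $H\times H$-orbit of symplectic leaves. The stratum and each of its leaves are cluster varieties. An initial chart is the open torus \eqref{word} of the double Bruhat cell $S(t^\lambda u,v,0)$. The seed is obtained from the seed of this cell by adding at most one vertex for each pair $(z,\alpha)$, where $\alpha$ is a simple root of $B'$ with $\langle\alpha,\mu_z\rangle>0$.
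\end{theorem}

\begin{proof}
Lemma~\ref{lm:word} and Theorem~\ref{th:move} give a toric chart whenever \eqref{degree} holds. By Lemma~\ref{lm:strata}, Theorem~\ref{th:criterion} applies with $\HH=H\times H$. A missing divisor either meets the double Bruhat cell, or is one of the divisors of Remark~\ref{rm:divisors}.
\end{proof}

\begin{example}
Take $G=GL_2$, $u=1$, $v=t\cdot\mathrm{Id}$, and simple zeros of the determinant at $z_1\ne z_2$. The stratum consists of the loops
\[
T=\begin{pmatrix}t+w&a\\ ct&t+z_1z_2/w\end{pmatrix}\eta,\qquad ac=\frac{(w+z_1)(w+z_2)}{w},\quad w\in\C^*,\ \eta\in H.
\]
With $B'=B^-$ we have $\Phi(T)=y_0(a_1)y_1(a_2)\,\eta\,t$, where $a=a_1$ and $w=a_1a_2$. There are two missing divisors $\{a=0,\ w=-z_i\}$. They give $X_i=z_i/(a_1a_2)$, with $\nu_i(a_1)=1$ and $\nu_i(a_2)=-1$. If instead $z_1=z_2=z$ and $T(z)\ne0$, the two vertices merge into one, with $\nu(a_1)=2$ and $\nu(a_2)=-2$.
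\end{example}

\begin{remark}
The reduction $M_{12}^N=1$ proposed in \cite{Ch} makes the coefficients of positive powers of $t$ in $T(t)$ periodic. Periodicity means that $T$ has at most simple poles at the $N$th roots of unity, and no other poles on $\mathbb P^1$. For invertible loops this condition defines a union of strata. So all leaves of this reduction in $GL_n(K)$ are cluster varieties, whatever the ranks of the residues.
\end{remark}

\section{Quantum realizations and twisted Yangians}

In this section $G=GL_n$. The elements of length zero are the powers of
\[
\varpi=E_{12}+\dots+E_{n-1,n}+tE_{n1}.
\]
We write $\mathbf 1_k=(1,\dots,1,0,\dots,0)$, with $k$ units.

\subsection{Quantum Lax matrices}

Let $P$ be the permutation matrix, so that $R^{\tr}=PRP$ and $R-R^{-\tr}=(q-q^{-1})P$. A \emph{quantum matrix} is a solution of $RM_1M_2=M_2M_1R$. It satisfies the same relation with $R^{-\tr}$, and so it solves \eqref{RTT}. Scalar functions and $\varpi^{\pm1}$ also solve \eqref{RTT}. So does a product of solutions whose entries commute with one another.

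An \emph{elementary factor} is a quantum matrix $\eta+bE_{j,j+1}$ or $\eta+bE_{j+1,j}$ with $\eta$ diagonal, or a conjugate of such a matrix by a power of $\varpi$. Its relations say that the entries of $\eta$ and $b$ commute up to powers of $q$. Taking these entries invertible, we get a quantum torus. Elementary factors quantize the letters of \eqref{word}. We need one more factor, which carries a zero of corank $k$.

\begin{lemma}\label{lm:lax}
Let $\iota\colon\C^k\to\C^n$ be the inclusion of the last $k$ coordinates, and $\rho\colon\C^n\to\C^k$ the projection to the first $k$. Let $M$ be an invertible quantum matrix such that $\Delta=\rho M^{-1}\iota$ is invertible. Then
\[
L(t)=M-\frac tz\,\iota\Delta^{-1}\rho
\]
satisfies \eqref{RTT}. At $q=1$, we have $\det L=(1-t/z)^k\det M$, and $L(z)$ has corank $k$.
\end{lemma}

When the complementary block $M_{12}$ is invertible, $-\Delta^{-1}$ is the element $T_1^-=M_{22}M_{12}^{-1}M_{11}-M_{21}$ of \cite{Ch}. Classical loop matrices attached to points of Grassmannians appear in \cite{Fr}.

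\begin{proof}
Put $F=\iota\Delta^{-1}\rho$. The relation for $M$ implies
\[
M_2R^{-1}M_1^{-1}=M_1^{-1}R^{-1}M_2,\qquad RM_2^{-1}M_1^{-1}=M_1^{-1}M_2^{-1}R .
\]
The matrix $R$ is lower triangular in the first factor. So $R\iota_1=\iota_1R'$ and $\rho_1R=R''\rho_1$, with $R'$ and $R''$ invertible. Multiply the first relation by $\rho_1$ on the left and by $\iota_1$ on the right. This gives $M_2R''^{-1}\Delta_1=\Delta_1R'^{-1}M_2$, that is, $R'\Delta_1^{-1}M_2=M_2\Delta_1^{-1}R''$. Therefore
\begin{equation}\label{FM}
RF_1M_2=M_2F_1R,\qquad R^{-\tr}M_1F_2=F_2M_1R^{-\tr}.
\end{equation}
The second identity is obtained from the first by conjugation with $P$. Both $\iota_1\iota_2$ and $\rho_1\rho_2$ intertwine $R$ with the $R$-matrix of size $k$. So the second relation for $M^{-1}$ shows that $\Delta^{-1}$, and hence $F$, is a quantum matrix.

Now expand \eqref{RTT} for $L$. The coefficients of $t$ and $s$ are the relations for $M$. Those of $t^2s$ and $ts^2$ are the relations for $F$. Those of $t^2$ and $s^2$ are \eqref{FM}. By \eqref{FM}, the coefficient of $ts$ is proportional to
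\[
(PM_1F_2-F_2M_1P)+(PF_1M_2-M_2F_1P)=0 .
\]
At $q=1$ we have $\det L=\det M\,\det(1-\frac tz\Delta^{-1}\Delta)$ and $L(z)M^{-1}\iota=0$. This proves the last assertion.
\end{proof}

\begin{theorem}\label{th:quantum}
For every nonempty stratum $S$ of $GL_n(K)$ there is a solution of \eqref{RTT} whose entries are rational functions of $t$ with coefficients in a quantum torus, and which becomes at $q=1$ a birational Poisson map from a torus to $S$.
\end{theorem}

\begin{proof}
For $0<k<n$, let $M=U_1\cdots U_k$. Here $U_a$ is a product of upper-triangular elementary factors with the indices $a+n-k-1,\dots,a+1,a$, in this order, and each factor has its own variables. This is the standard reduced word of a Grassmannian permutation of length $k(n-k)$.

A path contributing to an entry of $M$ takes at most one step in each $U_a$. Along a path contributing to $M^{-1}$, the number $j-a$ strictly increases, where $j$ is the index of a step taken in $U_a^{-1}$. So the nonzero entries of $M$ and $M^{-1}$ lie at most $k$ and $n-k$ places above the diagonal, respectively. Each entry on the outermost diagonal comes from a single path. Hence $\Delta$ and the upper right $(n-k)\times(n-k)$ block $M_{12}$ of $M$ are lower triangular, with monomials on the diagonal. Lemma~\ref{lm:lax} now gives a matrix $L_{k,z}$ over a quantum torus.

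At $q=1$ we have $L_{k,z}(0)=M\in B$, and
\[
\bigl(L_{k,z}\varpi^{-k}\bigr)(\infty)=\begin{pmatrix}M_{12}&0\\ M_{22}&-\Delta^{-1}/z\end{pmatrix}\in B^- .
\]
So $L_{k,z}$ lies in the stratum with $u=1$, $v=\varpi^k$ and a single zero of type $\mathbf 1_k$ at $z$. It determines $M$, which depends on $k(n-k)+n$ parameters.

For a general stratum, write $\mu_z=\sum_{k=1}^nm_{z,k}\mathbf 1_k$ with $m_{z,k}\ge0$ for $k<n$. Let $|\mu|$ be the sum of all entries of all $\mu_z$. Put
\[
T=\prod_z(1-t/z)^{m_{z,n}}\cdot\prod L_{k,z}\cdot T'' .
\]
Here $L_{k,z}$ occurs $m_{z,k}$ times, with independent variables each time, and $T''$ is the quantized word \eqref{word} for $S(u,\varpi^{-|\mu|}v,0)$. This matrix solves \eqref{RTT}. It does not change when a diagonal matrix is transferred from one factor to the next. So its coefficients lie in the quantum torus of invariants of these transformations. At $q=1$ the corresponding torus has dimension $\dim S$.

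At $q=1$, the partial products define a chain of modifications of the standard bundle. Such chains form an irreducible convolution variety of dimension $\dim Y$. It maps birationally to the closure of the variety $Y$ of \eqref{Y}, by the usual resolution of affine Schubert varieties by chains of minuscule modifications. The chain determines the factors, up to the above transformations and a final right factor in $H$. Counting dimensions, we see that the generic product lies in $S$ and that the map is birational. It is Poisson by \eqref{RTT}.
\end{proof}

\subsection{Twisted Yangians}

Put $T^*(t)=T(1/t)^{\tr}$, and fix $\epsilon\in\{0,1\}$. The anti-automorphism $*$ exchanges $I_z$ with $I_{1/z}$ and sends $r$ to $-r$. So $A\mapsto t^\epsilon A^*$ is a Poisson involution of $G(K)$. Its fixed loops form the phase space of the affine reflection equation.

At a fixed point of a Poisson involution, the Poisson tensor is a sum $\pi^{++}+\pi^{--}$ of tensors in the two eigenspaces. The component $\pi^{++}$ is a Poisson structure on the fixed locus \cite{Xu}. It follows that equivariant Poisson maps restrict to Poisson maps of fixed loci. In our case the bracket is
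\[
2\{A_1(t),A_2(s)\}=[r(t,s),A_1A_2]+A_1r^{t_1}(1/t,s)A_2-A_2r^{t_1}(1/t,s)A_1,
\]
where $t_1$ is transposition in the first factor. This is the semiclassical limit of the affine reflection equation of \cite{Ch}.

A \emph{twisted stratum} is a nonempty set
\[
Z=\{A\in S(u,v,\mu):A=t^\epsilon A^*\}.
\]
It is smooth and quasi-affine. The torus $H$ acts on it by $A\mapsto\eta A\eta$. Taking invariant parts in Lemma~\ref{lm:strata}, we see that this action and the Hamiltonian vector fields span the tangent spaces of $Z$.

We call $Z$ \emph{regular at $\pm1$} if $A$ has no pole at $\pm1$ and $\det A$ has no multiple zero there. The identity $\det A(t)=t^{\epsilon n}\det A(1/t)$ then shows that $\det A(1)\ne0$. It also shows that the order of $\det A$ at $-1$ is the number $\delta\in\{0,1\}$ determined by $\epsilon n=2d+\delta$, $d\in\Z$.

\begin{theorem}\label{th:twisted}
A twisted stratum that is regular at $\pm1$ is irreducible. It is a cluster variety, and so is each of its symplectic leaves.
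\end{theorem}

We first treat the loops without other singularities. Let $\mathcal X$ be the set of Laurent polynomial matrices $A=t^\epsilon A^*$ with $\det A\in\C^*\,t^d(1+t)^\delta$. Put $\mathcal X_0=\mathcal X\cap\varpi^dI_0$.

\begin{lemma}\label{lm:forms}
The set $\mathcal X_0$ is a single $H$-orbit. For every $A\in\mathcal X$ there is $\gamma\in GL_n(\C[t^{\pm1}])$ with constant determinant such that $\gamma A\gamma^*\in\mathcal X_0$.
\end{lemma}

\begin{proof}
Regard $A$ as a $\Z\times\Z$ matrix with $A_{i+n,l+n}=A_{i,l}$. For $1\le i,l\le n$, its entry $A_{i,l+kn}$ is the coefficient of $t^k$ in the entry $(i,l)$ of $A(t)$. Then $I_0$ is upper triangular, $*$ is transposition, and the symmetry reads
\begin{equation}\label{sym}
A_{i,l}=A_{l-\epsilon n,\,i}.
\end{equation}

For $A\in\mathcal X_0$, all entries with $l-i<d$ vanish, and the entries $A_{i,i+d}$ are nonzero. By \eqref{sym}, $A$ is supported on $d\le l-i\le d+\delta$ and is determined by the $A_{i,i+d}$. The torus acts on these entries by the characters $\eta_i\eta_{i+d}$, with indices modulo $n$. These characters are independent, except when $\epsilon=1$ and $n$ is even. In that case both the characters and the entries are equal in pairs. So $\mathcal X_0$ is the orbit of $\varpi^d+\delta\varpi^{d+1}$.

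Let $\mathcal B^-=I_\infty\cap GL_n(\C[t^{\pm1}])$. Every $A\in\mathcal X$ has a Birkhoff type $w$, defined by $A\in\mathcal B^-wI_0$. Among all the matrices $\gamma A\gamma^*$, choose one whose type has minimal length, and call it $A$. Since $(\mathcal B^-)^*\subset I_0$, we may assume that $A\in wI_0$. View $w$ as a periodic bijection of $\Z$, so that row $i$ of $A$ begins in column $w(i)$. The sum of $w(i)-i$ over a period is $nd$. By \eqref{sym}, the entry $A_{w(i)-\epsilon n,\,i}$ is nonzero. Hence
\begin{equation}\label{excess}
E(i):=i+\epsilon n-w(w(i))\ge0,\qquad \sum_{i=1}^nE(i)=\epsilon n^2-2nd=\delta n .
\end{equation}

Suppose that $\ell(w)>0$, and choose $j$ with $w(j)>w(j+1)$. Put $A(a)=x_j(a)Ax_j(a)^*$. By semicontinuity of the type and by minimality, $A(a)$ has type $w$ for generic $a$. On the other hand, $x_j(a)A$ has the shorter type $w\circ s_j$ for $a\neq0$. So $A(a)$ has type $w\circ s_j$ or $s_j\circ w\circ s_j$. Therefore $w$ commutes with $s_j$, and
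\[
w(j)=j+1+kn,\qquad w(j+1)=j+kn
\]
for some $k$. Then $E(j)=E(j+1)=(\epsilon-2k)n$, and \eqref{excess} forces $\epsilon=k=0$.

Rows $j$ and $j+1$ now vanish to the left of column $j$. Their diagonal block is $\left(\begin{smallmatrix}0&b\\ b&c\end{smallmatrix}\right)$ with $b\ne0$. In $A(a)$ this block is still invertible, and its upper left entry is $2ab+a^2c$. The other rows begin where they did before. So $A(a)$ has type $w\circ s_j$ for generic $a$, a contradiction. Hence $\ell(w)=0$ and $A\in\mathcal X_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:twisted}]
Choose one point from each pair $\{z,1/z\}$ with $z\ne\pm1$ and $\mu_z\ne0$. Let $\Sigma$ be the set of chosen points, and put $S^+=S(u\varpi^{-d},1,\mu|_\Sigma)$. Consider the map
\begin{equation}\label{TAT}
S^+\times\mathcal X_0\to Z,\qquad (T,A')\mapsto TA'T^* .
\end{equation}
This is a version of the construction of the twisted Yangian from the loop algebra used in \cite{Ch}.

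For $A\in Z$, let $y(A)$ be the bundle with the coset $AI_z$ at $z\in\Sigma$, the coset $A\varpi^{-d}I_0$ at $0$, and trivial cosets elsewhere. If $A=TA'T^*$ as in \eqref{TAT}, then $y(A)=To$. Conversely, if $y(A)=To$, then $T\in S^+$ and $T^{-1}A(T^*)^{-1}\in\mathcal X_0$. So \eqref{TAT} identifies $(S^+\times\mathcal X_0)/H$ with the open subset of $Z$ on which $y(A)$ is standard. Here $H$ acts freely, by $(T,A')\mapsto(T\eta^{-1},\eta A'\eta)$.

We show that this subset is dense. Let $A\in Z$. Bundles on $\mathbb P^1\setminus\{0\}$ are trivial, so there is $g\in G(K)$ with $gI_z=y(A)_z$ for all $z\ne0$. Then $A'=g^{-1}A(g^*)^{-1}$ lies in $\mathcal X$. The matrix $\gamma$ given by Lemma~\ref{lm:forms} is a product of elementary matrices and a constant diagonal matrix. So there is a family $A'_\theta\in\mathcal X$ over a smooth irreducible base that contains $A'=A'_{\theta_0}$ and a point of $\mathcal X_0$.

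Let $y_\theta$ be the bundle with the coset $A'_\theta\varpi^{-d}I_0$ at $0$ and trivial cosets elsewhere. It is standard for generic $\theta$. The standard bundle $g^{-1}o$ is a modification of $y_{\theta_0}=g^{-1}y(A)$ at $\Sigma\cup\{0\}$. Modifications of $y_\theta$ of this fixed type form a smooth fibration over the base. Choose a local holomorphic section through $g^{-1}o$. Since being standard is open, the section has the form $g_\theta^{-1}o$ with $g_{\theta_0}=g$. The loops $A_\theta=g_\theta A'_\theta g_\theta^*$ lie in $Z$ and tend to $A$. The bundle $y(A_\theta)=g_\theta y_\theta$ is standard for generic $\theta$. This proves density, and hence irreducibility.

The map \eqref{TAT} is the restriction of the triple product to the fixed locus of the involution $(T,A',T')\mapsto(T'^*,t^\epsilon A'^*,T^*)$. It is therefore Poisson, with half of the Sklyanin bracket on $S^+$. The set $\mathcal X_0$ is a twisted stratum and a single $H$-orbit, so its bracket is log-canonical. The coefficients are rational, as one sees by evaluating at $\varpi^d+\delta\varpi^{d+1}$. Let $\TT\subset S^+$ be the open torus of Theorem~\ref{th:main}. Then $(\TT\times\mathcal X_0)/H$ is a toric chart of $Z$, and Theorem~\ref{th:criterion} applies.
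\end{proof}

For $\epsilon=1$, the fixed loops with $u=1$ and without poles in $\C^*$ are the pencils $\mathbb A+t\mathbb A^{\tr}$ with $\mathbb A\in B$. The bracket on $\mathbb A$ is that of the constant reflection equation. The unipotent matrices form the Poisson subvariety studied in \cite{Bo,U,ChSh}. The Smith form of the pencil is equivalent to the Jordan form of $\mathbb A\mathbb A^{-\tr}$. We obtain the following statement.

\begin{corollary}
Consider a symplectic leaf of the space of unipotent upper-triangular matrices on which neither $1$ nor $-1$ is a multiple eigenvalue of $\mathbb A\mathbb A^{-\tr}$. This leaf is a cluster variety, whatever the Jordan blocks at the other eigenvalues are.
\end{corollary}

\begin{example}\label{ex:cayley}
The condition cannot be omitted. For $n=3$, let $x,y,z$ be the entries of $\mathbb A$ above the diagonal. The bracket is, up to a constant, the Jacobian bracket of $x^2+y^2+z^2-xyz$. So the smooth locus of the Cayley cubic $x^2+y^2+z^2-xyz=4$ is a leaf. On it, $\det(\mathbb A+\mathbb A^{\tr})=0$. The substitution
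\[
x=a+a^{-1},\qquad y=b+b^{-1},\qquad z=ab+(ab)^{-1}
\]
identifies this leaf with the quotient of $(\C^*)^2\setminus\{\pm1\}^2$ by inversion. Its fundamental group is thus the nonabelian group $\Z^2\rtimes\Z/2$. But if a smooth variety contains a torus as an open subset outside codimension two, then its fundamental group is a quotient of that of the torus. So this leaf has no toric chart, although it is covered by an open subset of a torus.
\end{example}

\section{Perspectives}

Theorem~\ref{th:main} settles the existence of cluster structures on all leaves of rational loop groups. Several related questions are not settled here.

The additional vertices of the seed are defined by orders of vanishing, and we have no closed formula for them in terms of a reduced word. The quantum realization is constructed only for $GL_n$, and its classical limit is a birational parameterization, which we do not claim to be one of the cluster charts. Rectangular and identically degenerate matrices $T(t)$, which are allowed in \cite{Ch}, are not treated.

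If $\mu_z=\mathbf 1_k$, the spectral curve $\det(y-T(t))=0$ has a point of multiplicity at least $k$ on the boundary $y=0$. Such singularities correspond to decorated Newton polygons in \cite{BGMS}. Our strata account for decorations on two parallel sides. For decorations on more sides, Theorem~\ref{th:criterion} suggests looking for a single log-canonical torus.

Finally, Example~\ref{ex:cayley} shows that the leaves of the reflection equation with higher singularities at $\pm1$ need a different statement. It would be interesting to know whether each of them has a cluster structure after passing to a finite cover or to a symplectic resolution.

\end{document}
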